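# Finite axiomatizability is undecidable for finite logical matrices and for the quasi-identities of finite algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite algebra has a finite basis of quasi-identities, even if the algebra has a single binary operation. This answers the quasi-equational form of Tarski's finite basis problem. We deduce that no algorithm decides whether the logic of a finite matrix has a finite Hilbert calculus, even for algebraizable logics with a single binary connective. Both problems are $\Sigma^0_2$-hard, and a finite axiomatization cannot be computed even when one is promised to exist. We also show that an algebraizable logic decided by the truth tables of a finitely restricted non-deterministic matrix is characterized by finitely many finite deterministic matrices.

## 1. Introduction

Toledo's thesis [20] (see also [4]) finds finite restricted non-deterministic matrices (RNmatrices) for logics given by finite Hilbert calculi. Its conclusion asks whether proof systems, such as tableaux and sequent calculi, can be extracted systematically from such semantics. It also asks for a theory of these semantics in the style of Blok and Pigozzi [2].

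We take up the extraction question for Hilbert calculi: *given a finite semantics, can one tell whether its logic has a finite calculus, and can one find it?* For algebraizable logics this leads to a problem of universal algebra, stated by Ježek, Maróti and McKenzie [10] as the *finite quasi-equational base problem*:

> Is it decidable whether a finite algebra has a finite basis for its quasi-identities?

### Previous results

*Identities.* McKenzie [15] solved Tarski's problem by showing that it is undecidable whether a finite algebra has a finite basis of identities. Ham and Jackson [9] proved a version relative to finite algebras. These results do not settle the question for quasi-identities, since neither finite basis property implies the other [1, 11].

*Quasi-identities.* The known general results are sufficient conditions. A finitely generated quasivariety is finitely based if it is relatively congruence-distributive (Pigozzi [17]), or even relatively congruence meet-semidistributive [5]; see also Maróti and McKenzie [13].

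*Matrices.* Every two-element matrix has a finite Hilbert calculus (Rautenberg [18]), but some three-element matrix has none (Wroński [21]). Every finite matrix has a finite multiple-conclusion calculus (Shoesmith and Smiley [19]). Monadicity and equivalence are undecidable for finite non-deterministic matrices, but decidable for deterministic ones [3, 7].

To my knowledge, the decidability of finite axiomatizability has remained open both for quasi-identities and for finite matrices.

### New results

A *groupoid* is an algebra with one binary operation.

**Theorem A.** The set of finite groupoids with a finite basis of quasi-identities is $\Sigma^0_2$-hard. In particular, neither it nor its complement is recursively enumerable. Moreover, no algorithm outputs a finite basis for every finite groupoid that has one, even if it may behave arbitrarily on other inputs.

**Theorem B.** The same statements hold for finite matrices and finite Hilbert calculi for their consequence relations. They hold already for deterministic matrices with one binary connective whose logics are algebraizable.

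Theorem B applies a fortiori to Nmatrices and RNmatrices. The next theorem shows that, for algebraizable logics, the deterministic case already covers the truth-table method of [20]. Its terms are defined in Section 8.

**Theorem C.** A finitely equivalential logic, in particular a Blok–Pigozzi algebraizable one, is characterized by an analytic finitely restricted RNmatrix if and only if it is characterized by finitely many finite deterministic matrices.

### Idea of the proof

From a linear bounded automaton $M$ we build a direct product of a *visible* algebra and a *hidden* algebra. The visible factor simulates $M$. It also has Boolean tests for all its elements, so finitely many axioms control it. The hidden factor contributes one infinite family of laws: for each $n$, there is no directed walk with $n$ inner vertices between two constants.

A simple invariant proves all these laws. An equation can express that invariant only with the help of a *key*, which is an accepting configuration of $M$. A walk with $n$ inner vertices is guaranteed to generate a key exactly when $M$ accepts $n$. So the laws that must be added as axioms correspond to the rejected inputs.

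Some ingredients are borrowed:

- Simulating a machine in a direct power, with one coordinate per tape cell, goes back to Kozen [12] and McKenzie [15].
- In [7], a term coding a halting computation makes certain truth values distinguishable. Our keys play a similar role.
- Section 5 doubles coordinates to obtain an algebraizable logic, as in [16].
- Section 6 is inspired by McKenzie's type reduction [14].
- Section 8 uses a cut-and-paste argument of the kind in [6].

## 2. Conventions

All signatures are finite. Many-sorted algebras have finitely many sorts, all nonempty. A *quasi-identity* is a universally quantified formula
$$u_1=v_1\ \&\ \cdots\ \&\ u_k=v_k\ \to\ u=v\qquad(k\ge0).$$

For a finite algebra $A$, let $Q(A)$ be the class of algebras in which any two distinct elements of the same sort are separated by a homomorphism to $A$. Members of $Q(A)$ satisfy the quasi-identities of $A$. By Mal'cev's theorem the converse holds too; we need it only for one-sorted algebras. A *basis* of $A$ is a set of quasi-identities whose class of models is $Q(A)$.

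A *machine* $M$ is a deterministic Turing machine with state set $\mathrm{St}$, initial state $q_0$, accepting state $q_{\rm acc}$ and tape alphabet $\Lambda$. On input $n\ge1$ it has cells $0,\dots,n+1$. Cells $0$ and $n+1$ hold end markers $\triangleleft,\triangleright\notin\Lambda$, the other cells are blank, and the head starts at cell $0$.

An instruction $(q,a,q',b,d)$ says: in state $q$, reading $a$, write $b$, enter $q'$, and move in direction $d\in\{L,R\}$. Markers are never changed or written elsewhere, and the head stays on the tape. Let $\mathrm{Rej}(M)$ be the set of $n\ge1$ for which $q_{\rm acc}$ is not reached.

## 3. The algebra of a machine

Fix $M$. Let $P=\{\triangleleft,-,\bullet,+,\triangleright\}$, with the eight *arrows*
$$(\triangleleft,-),\ (\triangleleft,\bullet),\ (-,-),\ (-,\bullet),\ (\bullet,+),\ (\bullet,\triangleright),\ (+,+),\ (+,\triangleright).$$
An element of $P$ describes where the head is relative to a given cell, with $\bullet$ meaning "here".

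Let $H=\{0,1,2,3\}$, and let $\pi$ be the transposition $(2\ 3)$. Call $0$ and $1$ *fixed*.

We define two algebras $A_v$ and $A_h$ with five sorts.

| Sort | In $A_v$ | In $A_h$ |
|---|---|---|
| $T$ (truth values) | $\{0,1\}$ | one point |
| $V$ (vertices) | $P$ | $H$ |
| $E$ (edges) | the eight arrows | $\{(u,u')\in H^2: u\text{ fixed}\Rightarrow u'\text{ fixed}\}$ |
| $C$ (configurations) | $(\mathrm{St}\times P\times\Lambda)\cup\{\bot\}$ | one point |
| $W$ | $\{0,1\}\times P$ | $H$ |

The operations are as follows. Those with values in $T$ or $C$ need to be described only in $A_v$.

- The Boolean operations $0,1,\wedge,\vee,\neg$ on $T$.
- For each element $a$ of $A_v$ of a sort $X\ne T$, a *test* $[x=a]\colon X\to T$. Its value is $1$ exactly at $a$. On $T$ we write $[x=1]$ for $x$ and $[x=0]$ for $\neg x$.
- The two projections $s,t\colon E\to V$, in both algebras.
- Constants $\sigma,\tau\in V$. They are $\triangleleft,\triangleright$ in $A_v$, and $0,2$ in $A_h$.
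- The constant $c_0=(q_0,\triangleleft,\text{blank})\in C$.
- $\mathrm{acc}\colon C\to T$, with value $1$ exactly on the triples whose state is $q_{\rm acc}$.
- $f\colon V\to W$ and $g\colon C\times V\to W$. In $A_v$, $f(p)=(1,p)$ and $g(c,p)=(\mathrm{acc}(c),p)$. In $A_h$, $f(u)=u$ and $g(c,u)=\pi u$.
- For each instruction $\iota=(q,a,q',b,d)$, an operation $\mathrm{step}_\iota\colon C\times E\to C$, defined next.

Given an arrow $e$, put $(p,p')=(s(e),t(e))$ if $d=R$, and $(p,p')=(t(e),s(e))$ if $d=L$. Suppose that $c=(q,p,\gamma)$ for some $\gamma$, and that one of the following holds:

- $a$ is a marker and $p=a$;
- $a\in\Lambda$ and $p\in\{-,+\}$;
- $a\in\Lambda$, $p=\bullet$ and $\gamma=a$.

Then $\mathrm{step}_\iota(c,e)=(q',p',\gamma')$, where $\gamma'=b$ if $p=\bullet$ and $\gamma'=\gamma$ otherwise. In all other cases the value is $\bot$.

Define
$$A=A_v\times A_h .$$
In $A$ we have
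$$f(p,u)=(1,p,u),\qquad g(c,(p,u))=(\mathrm{acc}(c),p,\pi u).\tag{$*$}$$
No operation has values in $E$, and only $c_0$ and the step operations have values in $C$.

In any algebra of this signature, a *key* is an element $c$ with $\mathrm{acc}(c)=1$. An *$n$-walk*, for $n\ge0$, is a sequence of edges $e_0,\dots,e_n$ with
$$s(e_0)=\sigma,\qquad t(e_i)=s(e_{i+1})\ \ (i<n),\qquad t(e_n)=\tau .$$
A *walk* is an $n$-walk for some $n$.

Let $\omega_n$ be the quasi-identity "if $e_0,\dots,e_n$ is an $n$-walk, then $0=1$". There is no walk in $A_h$, because $\sigma$ is fixed and $\tau$ is not. Hence $A$ satisfies every $\omega_n$.

For $n\ge1$, define vertices $v_0,\dots,v_{n+1}$ of the power $A_v^n$. The vertex $v_0$ is constantly $\triangleleft$, and $v_{n+1}$ is constantly $\triangleright$. For $1\le i,j\le n$, the coordinate $v_i(j)$ is $-$, $\bullet$ or $+$ according as $i<j$, $i=j$ or $i>j$. These vertices are pairwise distinct.

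For $0\le i\le n$, let $\varepsilon_i$ be the edge of $A_v^n$ from $v_i$ to $v_{i+1}$. Let $B_n$ be the subalgebra generated by $\varepsilon_0,\dots,\varepsilon_n$. These are its only edges, and they form an $n$-walk.

**Lemma 1.**

(a) $A_v$ has no $0$-walk. For $n\geq1$, its $n$-walks are exactly the sequences $\varepsilon_0(j),\dots,\varepsilon_n(j)$ with $1\le j\le n$.

(b) $B_n$ contains a key if and only if $M$ accepts $n$.

*Proof.* (a) The arrows force the vertex sequence of a walk to be $\triangleleft,-,\dots,-,\bullet,+,\dots,+,\triangleright$. Take $j$ to be the position of $\bullet$.

(b) Consider a configuration of $M$ with state $q$, head position $i$ and tape contents $\gamma_1,\dots,\gamma_n$. Code it by the element $c$ with $c(j)=(q,v_i(j),\gamma_j)$. The constant $c_0$ codes the initial configuration.

Suppose that $c$ is such a code and that $\mathrm{step}_\iota(c,\varepsilon_m)$ has no coordinate $\bot$. Then $\iota$ starts in state $q$. The relevant endpoint of $\varepsilon_m$ is $v_i$, so $m=i$ for a right move and $m=i-1$ for a left move. If $\iota$ reads a marker, then $v_i$ is constantly that marker. If $\iota$ reads $a\in\Lambda$, then $1\le i\le n$, and coordinate $i$ gives $\gamma_i=a$. Thus $\iota$ applies to the configuration, and the result codes its successor.

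Conversely, if $\iota$ applies, this choice of $m$ produces the code of the successor. Finally, a coordinate $\bot$ persists under all steps.

So the elements of sort $C$ in $B_n$ with no coordinate $\bot$ are exactly the codes of reachable configurations. The keys are those with state $q_{\rm acc}$. ∎

## 4. The quasi-identities of $A$

Let $\Sigma_0$ be the following finite set of quasi-identities. The letters $c,d$ have sort $C$, and $e,e'$ have sort $E$.

1. The Boolean algebra identities for $T$.
2. For $x$ of each sort, the elements $[x=a]$ are pairwise disjoint and have join $1$. For every basic operation $F$, including constants, and every argument tuple $\bar a$ from $A_v$,
$$\textstyle\bigwedge_i[x_i=a_i]\ \le\ [F(\bar x)=F^{A_v}(\bar a)].$$
3. $0=1\to x=y$, for each sort.
4. If $[c=a]=[d=a]$ for all $a$, then $c=d$. If $s(e)=s(e')$ and $t(e)=t(e')$, then $e=e'$.
5. $f(x)=f(y)\to x=y$; $\quad g(c,x)=g(d,y)\to x=y$; $\quad\mathrm{acc}(c)=\mathrm{acc}(d)\to g(c,x)=g(d,x)$.
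6. $f(x)=g(c,y)\to\mathrm{acc}(c)=1$; $\quad f(x)=g(c,y)\to f(y)=g(c,x)$.
7. $\mathrm{acc}(c)=1\to f(\sigma)=g(c,\sigma)$; $\quad f(s(e))=g(c,s(e))\to f(t(e))=g(c,t(e))$; $\quad f(\tau)=g(c,\tau)\to0=1$.

By the definitions and $(*)$, axioms 1–6 hold in both $A$ and $A_v$. In $A$, the equation $f(x)=g(c,x)$ says that $c$ is a key and the hidden component of $x$ is fixed. Hence axiom 7 holds in $A$.

Throughout Lemmas 2–4, $B$ is a model of $\Sigma_0$, possibly infinite, in which $0\ne1$.

For an ultrafilter $U$ of the Boolean algebra of sort $T$, let $\varphi_U(x)$ be the unique $a$ with $[x=a]\in U$.

**Lemma 2.** Each $\varphi_U$ is a homomorphism $B\to A_v$. These homomorphisms separate the elements of sorts $T$ and $C$.

*Proof.* The first statement is axiom 2. On $T$, we have $\varphi_U(x)=1$ exactly when $x\in U$, and ultrafilters separate the elements of a Boolean algebra. Distinct elements of sort $C$ differ in some test, by axiom 4. ∎

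For vertices $x,y$, write $xRy$ if $f(x)=g(c,y)$ for some $c$.

**Lemma 3.** If $B$ has no key, then $R$ is empty. If $B$ has a key $k$, then:

(a) $xRy$ if and only if $f(x)=g(k,y)$;

(b) $R$ is symmetric, and each vertex is related to at most one vertex;

(c) the set $\{x:xRx\}$ contains $\sigma$, omits $\tau$, and contains $t(e)$ whenever it contains $s(e)$.

In particular, if $B$ has a key, then it has no walk.

*Proof.* If $f(x)=g(c,y)$, then $c$ is a key by axiom 6, and $g(c,y)=g(k,y)$ for every key $k$ by axiom 5. This proves the first statement and (a). Axioms 5 and 6 then give (b), and axiom 7 gives (c). ∎

**Lemma 4.** If $B$ has no walk, then $B\in Q(A)$.

*Proof.* If $B$ has a key, put $Z=\{x:xRx\}$. Otherwise let $Z$ be the set of vertices reachable from $\sigma$ along zero or more edges. Note that $\sigma\ne\tau$ by Lemma 2. In both cases:

- $\sigma\in Z$, $\tau\notin Z$, and $s(e)\in Z$ implies $t(e)\in Z$;
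- $xRx$ implies $x\in Z$;
- $xRy$ with $x\ne y$ implies $x,y\notin Z$.

Partition the vertices into *blocks*: the two-element sets $\{x,y\}$ with $xRy$, and the remaining singletons.

*Colourings.* A *colouring* is a map $\chi$ from the vertices to $H$ such that:

- $\chi(x)$ is fixed exactly when $x\in Z$;
- $\chi(x)=\pi\chi(y)$ whenever $xRy$;
- $\chi(\sigma)=0$ and $\chi(\tau)=2$.

The first two conditions allow exactly two choices on each block, and these choices differ at every vertex of the block. Choices on different blocks are independent. The third condition determines the choices on the blocks of $\sigma$ and $\tau$. So colourings exist. Moreover:

(i) If $x,y$ lie in different blocks and $\lambda\in\{\mathrm{id},\pi\}$, some colouring has $\chi(x)\ne\lambda\chi(y)$.

Indeed, this is automatic if exactly one of $x,y$ lies in $Z$. Otherwise their blocks are not those of $\sigma$ and $\tau$ in either order, so the choice on one of them can be changed freely.

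The two vertices of a two-element block always receive different colours. With (i), this gives:

(ii) If $x\ne y$, some colouring has $\chi(x)\ne\chi(y)$.

*Homomorphisms to $A_h$.* Extend a colouring $\chi$ by
$$e\mapsto(\chi(s(e)),\chi(t(e))),\qquad f(x)\mapsto\chi(x),\qquad g(c,y)\mapsto\pi\chi(y).$$
Send the other elements of sort $W$ to arbitrary elements of $H$, and collapse the sorts $T$ and $C$. The first assignment gives an edge of $A_h$, because $Z$ is closed along edges. The other two are well defined by axiom 5 and the condition on $R$. The result is a homomorphism $B\to A_h$.

Thus $B$ has homomorphisms to both factors of $A$. It therefore suffices to separate any two distinct elements by a homomorphism to either factor.

*Separation.* Lemma 2 handles $T$ and $C$. Since $f$ is injective and edges are determined by their endpoints, separation in $W$ implies separation in $V$ and $E$.

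So let $w\ne w'$ have sort $W$, and suppose that no $\varphi_U$ separates them. The first component of $\varphi_U(f(x))$ is $1$, and that of $\varphi_U(g(c,x))$ is $\varphi_U(\mathrm{acc}(c))$. Up to symmetry there are four cases.

- One of $w,w'$ is a value of neither $f$ nor $g$. Its image in $A_h$ can be chosen freely.
- $w=f(x)$ and $w'=f(y)$. Then $x\ne y$, and (ii) applies.
- $w=g(c,x)$ and $w'=g(d,y)$. Comparing first components for all $U$ gives $\mathrm{acc}(c)=\mathrm{acc}(d)$. Hence $x\ne y$ by axiom 5, and (ii) applies.
- $w=f(x)$ and $w'=g(c,y)$. Comparing first components shows that $c$ is a key. Hence $xRy$ fails, by Lemma 3(a). If $x=y$, then $x\notin Z$, so every colouring has $\chi(x)\ne\pi\chi(x)$. If $x\ne y$, they lie in different blocks, and (i) applies. ∎

**Proposition 5.** The set $\Sigma_0\cup\{\omega_n:n\in\mathrm{Rej}(M)\}$ is a basis of $A$. If $n\in\mathrm{Rej}(M)$, then $B_n$ violates $\omega_n$, but deleting any one edge from $B_n$ leaves a subalgebra that belongs to $Q(A)$.

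*Proof.* All the listed quasi-identities hold in $A$. Let $B$ satisfy them. If $0=1$, then $B$ is trivial by axiom 3 and lies in $Q(A)$. Otherwise, by Lemma 4, it suffices to show that $B$ has no walk.

Suppose $e_0,\dots,e_n$ is a walk. Lemmas 1(a) and 2 give $n\ge1$. Since $B$ violates $\omega_n$, the machine accepts $n$. By Lemma 1(b), there is a term $K$ such that $K(\varepsilon_0,\dots,\varepsilon_n)$ is a key of $B_n$.

Each $\varphi_U$ maps our walk to $\varepsilon_0(j),\dots,\varepsilon_n(j)$ for some $j$. Hence
$$\varphi_U\big(\mathrm{acc}(K(e_0,\dots,e_n))\big)=1\quad\text{for every }U.$$
So $K(e_0,\dots,e_n)$ is a key of $B$, contradicting Lemma 3.

Now let $n\in\mathrm{Rej}(M)$. The algebra $B_n\le A_v^n$ satisfies axioms 1–6 and has no key. By axiom 6, the premises in axiom 7 never hold in it. Thus $B_n$ satisfies $\Sigma_0$. It violates $\omega_n$, since it has an $n$-walk and $0\neq1$.

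No operation produces edges, so deleting one edge leaves a subalgebra. This subalgebra has no walk, because the $v_i$ are distinct. By Lemma 4 it lies in $Q(A)$. ∎

## 5. Reduction to one sort

Give each sort $X$ two *slots*, $(X,0)$ and $(X,1)$. For a five-sorted algebra $B$, put
$$B^*=\prod_X (B_X\times B_X).$$
Write $x_j$ for the entry of $x$ in slot $j$. We equip $B^*$ with the following binary operations.

- For slots $i,j$ of the same sort, $\mathrm{cp}_{ij}(x,y)$ is $x$ with slot $i$ overwritten by $y_j$.
- For a basic operation $F\colon X\times Y\to X'$, the element $F^*(x,y)$ is $x$ with slot $(X',0)$ overwritten by $F(x_{(X,0)},y_{(Y,0)})$. For unary operations and constants, omit the missing arguments of $F$.

Homomorphisms act slot by slot, so $B\in Q(A)$ implies $B^*\in Q(A^*)$.

Let $x\equiv_Xy$ abbreviate the equation $\mathrm{cp}_{jj}(x,y)=x$, where $j=(X,0)$. In $B^*$ it says that $x_j=y_j$.

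Translate a five-sorted quasi-identity $\xi$ into $\xi^*$ as follows. Replace each $F$ by $F^*$, filling missing arguments with a dummy variable, and replace equality of sort $X$ by $\equiv_X$. Then $B$ satisfies $\xi$ if and only if $B^*$ satisfies $\xi^*$.

**Lemma 6.** If $A$ has a finite basis $\Sigma$, then $A^*$ has a finite basis.

*Proof.* For a slot $j$ of sort $X$, put $d_j(x)=\mathrm{cp}_{(X,0),j}(x,x)$. This term moves $x_j$ to slot $(X,0)$. Consider the following conditions on an algebra $N$ of the signature of $A^*$. Subscripts on $\equiv$ are omitted when the slot determines them.

(a) Each $\equiv_X$ is an equivalence relation. For $F\colon X\times Y\to X'$, the $\equiv_{X'}$-class of $F^*(x,y)$ depends only on the $\equiv_X$-class of $x$ and the $\equiv_Y$-class of $y$. It does not depend on an argument that $F$ lacks.

(b) $\xi^*$ holds for each $\xi\in\Sigma$.

(c) If $d_j(x)\equiv d_j(y)$ for all slots $j$, then $x=y$.

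(d) We have $d_i(\mathrm{cp}_{ij}(x,y))\equiv d_j(y)$ and
$$d_{(X',0)}(F^*(x,y))\equiv F^*(d_{(X,0)}(x),d_{(Y,0)}(y)).$$
Also $d_k(O(x,y))\equiv d_k(x)$ whenever the basic operation $O$ does not overwrite slot $k$.

These are finitely many quasi-identities, all true in $A^*$. Let $N$ satisfy them.

By (a), the quotients $B_X=N/{\equiv_X}$ form a five-sorted algebra $B$. By (b), $B\in Q(A)$. The map $x\mapsto(d_j(x)/{\equiv})_j$ from $N$ to $B^*$ is injective by (c) and a homomorphism by (d). Hence $N\in Q(A^*)$. ∎

## 6. Reduction to one binary operation

List the operations of $A^*$ as $F_1,\dots,F_m$. Put $\mu=3m+18$ and $I=\mathbb Z/\mu\mathbb Z$. For an algebra $B$ of this signature, let $B^\circ$ be the groupoid on $I\times B$ defined by the following table.

| Condition | $(i,a)\cdot(j,b)$ |
|---|---|
| $j=i$ | $(i+1,a)$ |
| $j=i+1$ | $(0,a)$ |
| $j=i+2$ | $(3,a)$ if $i=0$; otherwise $(0,a)$ |
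| $i\in\{0,3\}$, $j\in\{6,9\}$ | $(0,a)$ if $(i,j)=(3,9)$; otherwise $(3,a)$ |
| $i\in\{0,3\}$, $j=12$ | $(i,b)$ |
| $i\in\{0,3\}$, $j=15$ | $(0,a)$ if $i=3$; otherwise $(0,b)$ |
| $i=0$, $j=15+3k$, $1\le k\le m$ | $(0,F_k(a,b))$ |
| all other cases | $(i,a)$ |

The cases are disjoint, since in rows 4–7 the difference $j-i$ is a nonzero multiple of $3$ in $I$. The product has the form $(i\circ j,\,h_{ij}(a,b))$, where $h_{ij}$ is a projection or some $F_k$.

For $x=(i,a)$, $y=(j,b)$ and $z=(l,c)$, we have the term operations
$$S(x)=x\cdot x=(i+1,a),\qquad r(x)=x\cdot S(x)=(0,a),\qquad r_k(x)=S^k(r(x))=(k,a),$$
$$\hat F_k(x,y)=r(x)\cdot r_{15+3k}(y)=(0,F_k(a,b)),$$
$$\mathrm{is}_k(x)=S^{\mu-k}(x)\cdot S^{\mu-k+2}(x)=\begin{cases}(3,a)&\text{if }i=k,\\(0,a)&\text{otherwise.}\end{cases}$$
Read the index $3$ as true and $0$ as false. When $i\in\{0,3\}$, we also have
$$\mathrm{put}(x,y)=x\cdot r_{12}(y)=(i,b),$$
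$$\mathrm{sel}(x,y,z)=\mathrm{put}(x,y)\cdot r_{15}(z)=\begin{cases}(0,b)&\text{if }i=3,\\(0,c)&\text{if }i=0.\end{cases}$$
When $i,j\in\{0,3\}$, we have $x\cdot S^6(y)=(i\text{ nand }j,\ a)$. So all Boolean operations on these two indices are given by terms.

Define the finite groupoid
$$G=G_M=(A^*)^\circ .$$

If $B$ is a nontrivial member of $Q(A^*)$, then $B^\circ\in Q(G)$. Indeed, there is at least one homomorphism $\varphi\colon B\to A^*$, and the maps $\mathrm{id}\times\varphi$ separate the points of $B^\circ$.

**Lemma 7.** If $A^*$ has a finite basis $\Sigma$, then $G$ has a finite basis.

*Proof.* For a groupoid $N$ and an element $o\in N$, define
$$N_0=\{x:r(x)=x\},\qquad \mathfrak B=\{\beta:\mathrm{put}(\mathrm{is}_3(\beta),o)=\beta\},\qquad \beta_k(x)=\mathrm{put}(\mathrm{is}_k(x),o).$$
For $\beta\in\mathfrak B$ and $x,y\in N_0$, write $x=_\beta y$ for the equation $\mathrm{sel}(\beta,x,y)=y$. Interpret terms in $F_1,\dots,F_m$ on $N_0$ by means of the $\hat F_k$.

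When $N=G$, the set $N_0$ is a copy of $A^*$. The set $\mathfrak B$ is the two-element Boolean algebra with bottom $r(o)$ and top $r_3(o)$. The equation $x=_\beta y$ says "if $\beta$ is the top, then $x=y$". Hence $G$ satisfies the following conditions, for every $o$.

(a) $\mathfrak B$ is a Boolean algebra under the Boolean terms, with bottom $r(o)$ and top $r_3(o)$. The elements $\beta_k(x)$, $k\in I$, lie in $\mathfrak B$, are pairwise disjoint, and join to the top.

(b) $N_0$ contains all values of $r$ and of the $\hat F_k$. Each $=_\beta$ is a congruence of $N_0$.

(c) For $x,y\in N_0$, the set $\{\beta:x=_\beta y\}$ is an ideal of $\mathfrak B$. If it contains the top, then $x=y$.

(d) Each member of $\Sigma$ holds in $N_0$ with $=_\beta$ in place of equality.

(e) If $x\in N_0$ and $0^*(x,x)=_\beta1^*(x,x)$, then $\beta$ is the bottom. Here $0^*$ and $1^*$ come from the two constants of sort $T$.

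(f) For $i,j\in I$ and $\beta=\beta_i(x)\wedge\beta_j(y)$,
$$\beta\le\beta_{i\circ j}(x\cdot y)\qquad\text{and}\qquad r(x\cdot y)=_\beta h_{ij}(r(x),r(y)).$$

(g) If $r(x)=r(y)$ and $\beta_k(x)=\beta_k(y)$ for all $k$, then $x=y$.

Membership in $N_0$, membership in $\mathfrak B$, and $=_\beta$ are defined by equations. So, with $o$ as an extra variable, these conditions form a finite set of quasi-identities. Let $N$ satisfy them, and fix $o\in N$.

Let $U$ be an ultrafilter of $\mathfrak B$. By (b) and (c), the congruences $=_\beta$ with $\beta\in U$ form a directed family. Let $\theta_U$ be their union, and put $B_U=N_0/\theta_U$. By (d) and (e), $B_U$ is a nontrivial model of $\Sigma$. Hence $B_U^\circ\in Q(G)$.

Send $x\in N$ to $(k,\,r(x)/\theta_U)$, where $\beta_k(x)\in U$. By (f), this is a homomorphism $N\to B_U^\circ$.

These maps separate any $x\ne y$. If $\beta_k(x)\ne\beta_k(y)$ for some $k$, choose $U$ containing exactly one of the two. Otherwise $r(x)\ne r(y)$ by (g). Then the ideal $\{\beta:r(x)=_\beta r(y)\}$ is proper, and we choose $U$ disjoint from it. Hence $N\in Q(G)$. ∎

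**Proposition 8.** The groupoid $G_M$ is computable from $M$.

(a) If $\mathrm{Rej}(M)$ is finite, then $G_M$ has a finite basis.

(b) Suppose a set of quasi-identities, each with at most $k$ variables, defines $Q(G_M)$ among finite groupoids. Then every $n\in\mathrm{Rej}(M)$ satisfies $n<2k$.

*Proof.* All the constructions are explicit. Part (a) follows from Proposition 5 and Lemmas 6 and 7.

For (b), suppose $n\in\mathrm{Rej}(M)$ and $n\ge2k$. Put $N=(B_n^*)^\circ$.

The quasi-identity $\omega_n^*$ holds in $A^*$ and fails in $B_n^*$. Replace each variable $x$ in it by $r(x)$, and each $F_l$ by $\hat F_l$. The result holds in $G_M$ and fails in $N$. So $N\notin Q(G_M)$.

Any $k$ elements of $N$ involve at most $2k$ of the $n+1$ edges of $B_n$. They therefore lie in a subgroupoid $(B^*)^\circ$, where $B$ is $B_n$ with one edge deleted. By Proposition 5, $B^*$ is a nontrivial member of $Q(A^*)$, so this subgroupoid lies in $Q(G_M)$.

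Thus the finite groupoid $N$ satisfies every quasi-identity of $G_M$ with at most $k$ variables. This contradicts the hypothesis. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem A.** Let $W_e$ be the $e$-th recursively enumerable set. We use the standard fact that $\{e:W_e\text{ is finite}\}$ is $\Sigma^0_2$-complete.

Take a one-tape Turing machine that enumerates $W_e$ without repetition and enters a special state once for each new element. Let $M_e$, on input $n$, simulate its first $n$ steps. It rejects exactly when step $n$ enters the special state. With a suitable tape alphabet, $n$ cells suffice, and $M_e$ is computable from $e$.

Then $\mathrm{Rej}(M_e)$ is finite exactly when $W_e$ is finite. By Proposition 8, this happens exactly when $G_{M_e}$ has a finite basis.

For the last statement, let $M'_e$ reject $n$ exactly when the $e$-th Turing machine, started on a blank tape, halts at step $n$. At most one $n$ is rejected, so $G_{M'_e}$ always has a finite basis. By Proposition 8(b), any finite basis bounds the possible halting time. An algorithm that finds a basis would therefore solve the halting problem. ∎

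**Remark.** The same reduction applies to the property that a finite set of quasi-identities defines $Q(G)$ among *finite* groupoids. This property is $\Sigma^0_2$, since membership of a finite groupoid in $Q(G)$ is decidable. So it is $\Sigma^0_2$-complete. The property in Theorem A lies in $\Sigma^0_3$, and we do not determine its exact degree.

The logic of a matrix $(G,D)$ is defined as usual: $\Gamma\vdash\phi$ if every evaluation sending $\Gamma$ into $D$ sends $\phi$ into $D$. It is finitary when $G$ is finite. A *finite Hilbert calculus* for it is a finite set of axiom and rule schemata whose derivability relation is $\vdash$.

**Proof of Theorem B.** Let $G=G_M$, and put
$$D=\{(0,a):a_{(X,0)}=a_{(X,1)}\text{ for every sort }X\}.$$

The set $D$ is defined by a finite set $\mathrm{Eq}(x)$ of equations. These are $r(x)=x$ and $\widehat{\mathrm{cp}}_{(X,1),(X,0)}(x,x)=x$ for all $X$.

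Next we find a finite set $\Delta(x,y)$ of terms such that, in $G$,
$$\Delta(x,y)\subseteq D\iff x=y.$$
Let $x=(i,a)$ and $y=(i',b)$. The copying operations give a term $\mathrm{diag}(x)$ that copies each slot $(X,0)$ to $(X,1)$ and has index $0$. Its value always lies in $D$. Let $\Delta$ consist of the following terms.

- For each slot $j$, of sort $X$ say, the term obtained from $\mathrm{diag}(x)$ by writing $a_j$ in $(X,0)$ and $b_j$ in $(X,1)$. It is designated exactly when $a_j=b_j$.
- For each $k\in I$, the term $\mathrm{put}(\mathrm{is}_k(x)\oplus\mathrm{is}_k(y),\mathrm{diag}(x))$, where $\oplus$ is exclusive or. These terms are all designated exactly when $i=i'$.

Thus $\mathrm{Eq}$ and $\Delta$ are mutually inverse translations between the logic and the equational consequence of $Q(G)$. In other words, the logic is algebraizable, with equivalent quasivariety $Q(G)$ [2]. We recall why finite axiomatizations transfer.

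Suppose $G$ has a finite basis. Translate by $\Delta$ its members and the rules of reflexivity, symmetry, transitivity and congruence. Add the rules passing between $x$ and $\Delta(\mathrm{Eq}(x))$ in both directions. These finitely many rules are sound. If $\Gamma\vdash\phi$ with $\Gamma$ finite, then $\mathrm{Eq}(\phi)$ is derivable from $\mathrm{Eq}(\Gamma)$ using the basis. Translating that derivation gives a derivation of $\phi$ from $\Gamma$.

Conversely, suppose the logic has a finite calculus. Translate its rules by $\mathrm{Eq}$. Add the identities $\mathrm{Eq}(\Delta(x,x))$ and the quasi-identity $\mathrm{Eq}(\Delta(x,y))\to x=y$. All of these hold in $G$. If $G$ satisfies a quasi-identity with premises $u_i=v_i$ and conclusion $u=v$, then $\bigcup_i\Delta(u_i,v_i)\vdash\Delta(u,v)$. Translating the derivations proves that quasi-identity. So we have computed a finite basis from the calculus.

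Both parts of the proof of Theorem A now apply to the matrices $(G_M,D)$. ∎

## 8. Restricted non-deterministic matrices

Let $\mathcal V$ be a finite set of values, some of them designated. A *pattern* is a finite set of pairs $(\psi,a)$, where $\psi$ is a formula and $a\in\mathcal V$. A partial map $w$ from formulas to $\mathcal V$ *shows* the pattern if, for some substitution $\rho$, we have $w(\rho\psi)=a$ for all its pairs.

A *finitely restricted RNmatrix* is given by finitely many forbidden patterns. A *row* is a map on a subformula-closed set that shows none of them. A *valuation* is a row defined on all formulas. Consequence is preservation of designated values under valuations. The RNmatrix is *analytic* if every finite row extends to a valuation.

The tables of a finite Nmatrix can be written as forbidden patterns. So can the restrictions used in [20] for da Costa's logics $C_n$, such as "if $v(\alpha)=t$ then $v(\alpha\wedge\neg\alpha)=T$". Analyticity is the property that justifies the row-eliminating truth tables of [20, §5.4].

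A logic is *finitely equivalential* if there is a finite set $\Delta(x,y)$ of formulas with the following property. For every theory $\Theta$, the relation
$$\Omega_\Theta=\{(\alpha,\alpha'):\Delta(\alpha,\alpha')\subseteq\Theta\}$$
is a congruence of the formula algebra $\mathrm{Fm}$, and $\Theta$ is a union of its classes. Algebraizable logics have this property [2].

**Proof of Theorem C.** Given finitely many finite matrices, take their disjoint union. Forbid violations of their tables, and forbid two formulas from taking values in different matrices. This RNmatrix is analytic and has the same logic.

Conversely, suppose a finitely equivalential logic has an analytic finitely restricted RNmatrix. The valuations form a closed subset of $\mathcal V^{\mathrm{Fm}}$ that is stable under substitutions. So the logic is finitary and structural.

It is therefore characterized by the matrices $(\mathrm{Fm}/\Omega_\Theta,\ \Theta/\Omega_\Theta)$, where $\Theta$ is a theory maximal among those omitting some formula $\phi$. It suffices to bound the sizes of these matrices.

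Let $\ell\ge1$ bound the number of pairs in a forbidden pattern. Take variables $z_0,\dots,z_{\ell+1}$, and put
$$\Pi=\bigcup_{k=0}^{\ell}\Delta(z_k,z_{k+1}).$$
Let $S_0$ be the set of subformulas of $\Pi$, and let $\kappa=|\mathcal V|^{|S_0|}$.

Suppose $\alpha_0,\dots,\alpha_\kappa$ are pairwise inequivalent modulo $\Omega_\Theta$. By maximality and finitarity, some finite $\Theta_0\subseteq\Theta$ satisfies
$$\Theta_0,\ \Delta(\alpha_i,\alpha_j)\vdash\phi\qquad\text{for all }i\ne j.$$
We may assume that no $z_k$ occurs in $\Theta_0$, $\phi$ or the $\alpha_i$. Put
$$\Gamma_{ij}=\Theta_0\cup\Delta(\alpha_i,z_0)\cup\Pi\cup\Delta(z_{\ell+1},\alpha_j).$$
By transitivity, $\Gamma_{ij}\vdash\phi$ for $i\ne j$.

Let $\rho_i$ replace each $z_k$ by a fresh variable $z_k^i$. Then $\bigcup_i\rho_i\Gamma_{ii}\nvdash\phi$, since otherwise substituting $\alpha_i$ for each $z_k^i$ would give $\Theta_0\vdash\phi$. Choose a valuation $v$ that designates this union but not $\phi$. By the choice of $\kappa$, there are $i\ne j$ such that $v\rho_i$ and $v\rho_j$ agree on $S_0$.

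On the subformulas of $\Gamma_{ij}\cup\{\phi\}$, define
$$w(\psi)=\begin{cases}v(\rho_j\psi)&\text{if }z_{\ell+1}\text{ occurs in }\psi,\\ v(\rho_i\psi)&\text{otherwise.}\end{cases}$$
Then $w$ designates $\Gamma_{ij}$ but not $\phi$. We claim that $w$ is a row.

Suppose $w$ shows a forbidden pattern. The instance has at most $\ell$ formulas. Each contains at most two of the variables $z_k$, and if two, they are consecutive. So for some $k\le\ell$, none of these formulas contains both $z_k$ and $z_{k+1}$.

Let $\rho$ act as $\rho_i$ on $z_0,\dots,z_k$ and as $\rho_j$ on $z_{k+1},\dots,z_{\ell+1}$, fixing all other variables. For each formula $\psi$ of the instance, $v(\rho\psi)=w(\psi)$:

- If $\psi\in S_0$, then $\rho\psi$ is $\rho_i\psi$ or $\rho_j\psi$, and these have the same value.
- Otherwise $\psi$ contains at most one of the $z$-variables, namely $z_0$ or $z_{\ell+1}$, and the equality follows from the definition of $w$.

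Thus $v$ shows the forbidden pattern, which is impossible.

So $w$ is a row, and by analyticity it extends to a valuation. This contradicts $\Gamma_{ij}\vdash\phi$. Hence $\Omega_\Theta$ has at most $\kappa$ classes. ∎

For example, intuitionistic logic and infinite-valued Łukasiewicz logic have no analytic finitely restricted RNmatrix. Level-valuation tables such as Grätz's [8] are of a different kind, since they delete a row by comparing it with other rows.

Finally, [20, §4.2] characterizes every logic $L$ by a two-valued RNmatrix $\mathbf 2(L)$. Its valuations are the characteristic functions of the theories of $L$.

**Corollary 9.** Given a finite matrix with logic $L$, it is undecidable whether $\mathbf 2(L)$ is finitely restricted.

*Proof.* By Theorem B, it suffices to show that $\mathbf 2(L)$ is finitely restricted exactly when $L$ has a finite calculus.

A rule $\Gamma/\phi$ corresponds to forbidding the pattern with $1$ on $\Gamma$ and $0$ on $\phi$. So a finite calculus gives finitely many restrictions.

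Conversely, suppose finitely many forbidden patterns define the theories. Consider one of them, with $1$ on $\Gamma$ and $0$ on $\Gamma'$. The theory generated by $\Gamma$ does not show it, so $\Gamma\vdash\phi$ for some $\phi\in\Gamma'$. Choose one such rule $\Gamma/\phi$ for each pattern. These rules are sound. Any set closed under their instances shows no forbidden pattern and is therefore a theory. So the rules axiomatize $L$. ∎
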